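# Finite-time blow-up in the three-dimensional Keller–Segel–(Navier–)Stokes system and sharpness of the exponent 1/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove finite-time blow-up for the fully parabolic Keller–Segel system coupled by transport and buoyancy to the Stokes or Navier–Stokes equations. The result holds in every smooth bounded domain of $\mathbb R^3$, for every gravitational potential, initial velocity and positive mass. It covers the sensitivities $C_S(1+n)^{-\alpha}$ with $0\le\alpha<1/5$, including the classical constant sensitivity, and those with $\alpha<1/3$ close to $1/3$. The known boundedness condition $\alpha>1/3$ is therefore sharp, up to the endpoint, for the coupled system itself.

## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be a smooth bounded domain, $\phi\in C^2(\bar\Omega)$ and $\kappa\in\mathbb R$. We study

$$
\begin{cases}
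n_t+u\cdot\nabla n=\Delta n-\nabla\cdot(nS(n)\nabla c),\\
c_t+u\cdot\nabla c=\Delta c-c+n,\\
u_t+\kappa(u\cdot\nabla)u+\nabla \Pi=\Delta u+n\nabla\phi,\qquad \nabla\cdot u=0,\\
\partial_\nu n=\partial_\nu c=0,\quad u=0\quad\text{on }\partial\Omega .
\end{cases}\tag{1}
$$

### Previous results

Suppose $|S(n)|\le C_S(1+n)^{-\alpha}$. For $\kappa=0$, Wang and Xiang [3] proved global boundedness when $\alpha>1/2$. Zheng [1] and Winkler [2] reached $\alpha>1/3$. In that range, [1] also gives global weak solutions for every $\kappa$.

The exponent $1/3$ is called optimal by comparison with the fluid-free system, which has radial blow-up solutions in a ball when $\alpha<1/3$ [4–7]; see [8] for a recent radial criterion. As explained in [2], these solve (1) when $\phi\equiv0$ and $u\equiv0$. They give no information when gravity sets the fluid in motion and breaks the symmetry. This matters because prescribed flows [9], and even buoyancy-driven flows [10], can suppress chemotactic blow-up.

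The best previous blow-up result with buoyancy is that of Li and Zhou [11]. They treat $\Omega=\mathbb R^3$ and $S\equiv1$, with the signal equation replaced by $-\Delta c=n$. Their proof perturbs an explicit self-similar solution of the parabolic–elliptic model. That model has many self-similar solutions [12–14].

To my knowledge, no blow-up was known for (1) with a moving, buoyancy-driven fluid. I also know of no earlier construction of backward self-similar profiles for the fully parabolic system.

### Main result

**Theorem 1.** There is $\alpha_0<1/3$ with the following property. Let
$$
\alpha\in[0,\tfrac15)\cup(\alpha_0,\tfrac13),\qquad S(n)=C_S(1+n)^{-\alpha},\quad C_S>0,\qquad a=\frac2{1-\alpha}.
$$
Then there are $\delta>0$, $p>3$ and a positive function $U(r)\asymp(1+r)^{-a}$ for which the following holds.

Take any $\Omega,\phi,\kappa$ as above, $x_0\in\Omega$, $\eta>0$, and a divergence-free $u_0\in H^2\cap H^1_0$. Let $n_*>0$ and $c_*\ge0$ be smooth on $\bar\Omega$ with vanishing normal derivatives. Then there are smooth $n_0>0$, $c_0\ge0$ and $T\in(0,\eta)$ with
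$$
\int_\Omega n_0=\int_\Omega n_*,\qquad \|n_0-n_*\|_{L^1}+\|c_0-c_*\|_{W^{1,1}}<\eta,
$$
such that (1) has a classical solution on $[0,T)$ with data $(n_0,c_0,u_0)$ satisfying
$$
\Big|n(x,t)-\big(C_S(T-t)\big)^{-a/2}\,U\Big(\frac{|x-x_0|}{\sqrt{T-t}}\Big)\Big|\le C\big(|x-x_0|^2+T-t\big)^{(\delta-a)/2}
$$
and $\sup_{t<T}\|u(t)\|_{L^p}<\infty$.

In particular, $n$ blows up at time $T$, only at $x_0$, and $\|n(t)\|_\infty\asymp(T-t)^{-1/(1-\alpha)}$.

**Corollary 2.** Fix any $\Omega,\phi,\kappa$ and any $\alpha\in[0,1/3)$. There is a smooth $S$ with $0<S(n)\le(1+n)^{-\alpha}$ for which (1) has finite-time blow-up solutions of every positive mass.

To see this, take $S=(1+n)^{-\alpha'}$ with $\max\{\alpha,\alpha_0\}<\alpha'<1/3$. Thus the number $1/3$ in the boundedness theorems of [1, 2] cannot be lowered for any domain or potential. Taking $\phi=0$ and $u_0=0$ in Theorem 1 also gives finite-time blow-up for the classical fully parabolic Keller–Segel system in every smooth bounded domain of $\mathbb R^3$.

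**What is not proved.** I do not compute $\alpha_0$ or claim stability of the blow-up. For the exact sensitivity $C_S(1+n)^{-\alpha}$, the exponents $1/5\le\alpha\le\alpha_0$ and $\alpha=1/3$ remain open. By Theorem A below, the first range lacks only the solution of an ODE problem.

## 2. Self-similar profiles

Let $0\le\alpha<1/3$, and put $q=1-\alpha$, $a=2/q\in[2,3)$, $\varepsilon=3-a$ and $\langle r\rangle=(1+r^2)^{1/2}$. For functions of $r\ge0$ define
$$
Df=-\frac{f'}r,\qquad \mathcal Af(r)=\int_0^1f(rs)s^2\,ds,
$$
$$
\Lambda f=\tfrac12(rf'+af),\qquad Lf=-f''-\frac4rf'+\Lambda f .
$$
Thus $L=-\Delta+\Lambda$ on radial functions in $\mathbb R^5$. If $m=\mathcal AU$, then
$$
U=3m+rm',\qquad \Lambda m=\tfrac12(U-\varepsilon m),\qquad Lm=DU+\Lambda m.\tag{2}
$$
For $Z=B+r^2$, direct computation gives
$$
LZ^{-\beta}=(\tfrac a2-\beta)Z^{-\beta}+\beta(B+6-4\beta)Z^{-\beta-1}+4\beta(\beta+1)BZ^{-\beta-2}.\tag{3}
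$$

A **profile** is a pair $U\in C^1[0,\infty)$, $w\in C^2[0,\infty)$ with $U'(0)=w'(0)=0$, $U\asymp\langle r\rangle^{-a}$ and $|w|\lesssim\langle r\rangle^{-a}$, such that, with $m=\mathcal AU$,
$$
DU+\tfrac12U=U^qw+\tfrac\varepsilon2m,\qquad Lw=DU.\tag{4}
$$

Given a profile, set $f(s)=C_Ss^q$. For $t<0$ and $r=|x|/\sqrt{|t|}$ define
$$
N=(C_S|t|)^{-a/2}U(r),\qquad W=-(C_S|t|)^{-a/2}w(r)\,x .
$$
We have $N=\nabla\cdot\big((C_S|t|)^{-a/2}m(r)x\big)$ and $\Delta(g(|x|)x)=(g''+4g'/|x|)x$. Hence (4) gives
$$
N_t=\Delta N-\nabla\cdot(f(N)W),\qquad W_t=\Delta W+\nabla N.\tag{5}
$$
Here $W$ plays the role of $\nabla c$. By parabolic regularity, $N$ and $W$ are smooth for $t<0$.

Theorem 1 follows from three results.

**Theorem A.** If $0\le\alpha<1/3$ and a profile exists, then the conclusion of Theorem 1 holds for this $\alpha$.

**Theorem B.** For $0\le\alpha<1/5$ there are infinitely many profiles.

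**Theorem C.** A profile exists for every $\alpha<1/3$ sufficiently close to $1/3$.

Auxiliary notation is local to each of the following sections.

## 3. From a profile to blow-up: proof of Theorem A

The fluid is a subcritical perturbation precisely because $a<3$. For $a=2$, this observation is due to Li and Zhou [11]. We invert the linearized operator in the spirit of Kondrat'ev's theory of conical points [15], and then use an inner–outer gluing, as in [16].

### 3.1 A weighted estimate

On $\mathbb H=\mathbb R^3\times(-\infty,0)$ let $\rho=(|x|^2+|t|)^{1/2}$. Let $X_b$ be the space with norm $\|v\|_b=\|\rho^bv\|_{L^\infty}$. Put $\Gamma(x,\tau)=\tau^{-2}e^{-\gamma|x|^2/\tau}$, where $\gamma>0$.

**Lemma 3.** Let $b>0$, $3<p\le\infty$ and $0\le\sigma\le1-3/p$. Suppose $|F|\le\rho^{-b-1+3/p+\sigma}g$ with $\sup_s\|g(s)\|_{L^p}\le1$. If $\sigma>0$, suppose also that $F=0$ for $s<-T$. Then
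$$
\int_{-\infty}^t\!\int\Gamma(x-y,t-s)|F(y,s)|\,dy\,ds\le CT^{\sigma/2}\rho(x,t)^{-b}.
$$

*Proof.* Let $\tau=t-s$. Since $\rho(y,s)^2\ge\tau$,
$$
\rho(x,t)^2+\tau\le2\rho(y,s)^2\big(1+|x-y|^2/\tau\big).
$$
The Gaussian absorbs powers of the last factor. Hölder's inequality in $y$ therefore bounds the integral by
$$
C\int\tau^{-\frac12-\frac3{2p}}\big(\rho(x,t)^2+\tau\big)^{-\frac12(b+1-\frac3p-\sigma)}d\tau .
$$
If $\sigma=0$, this is $C\rho^{-b}$ by scaling. If $\sigma>0$, it is at most $C\rho^{-b}\int_0^T\tau^{\sigma/2-1}d\tau$. ∎

### 3.2 The linearized problem

On $\mathbb H$ define
$$
\mathcal Gv=\int_{-\infty}^t\nabla e^{(t-s)\Delta}v(s)\,ds,\qquad \mathcal Bv=f'(N)Wv+f(N)\mathcal Gv,
$$
$$
\mathcal Kv=-\int_{-\infty}^t\nabla\cdot e^{(t-s)\Delta}\mathcal Bv(s)\,ds .
$$
We have $N\asymp\rho^{-a}$ and $|W|\lesssim\rho^{1-a}$. Hence $|f'(N)W|\lesssim\rho^{-1}$ and $f(N)\lesssim\rho^{-2}$. By Lemma 3, the maps $\mathcal G:X_b\to X_{b-1}$ and $\mathcal K:X_b\to X_b$ are bounded for every $b>1$.

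**Lemma 4.** The operator $I-\mathcal K$ is invertible on $X_b$ for all but countably many $b>1$.

*Proof.* Identify $v$ with the sequence $v_j(x,t)=v(2^jx,4^jt)$, $j\in\mathbb Z$, in $\mathcal Y=L^\infty(\{1\le\rho<2\})$. Then $\|v\|_b\asymp\sup_j2^{bj}\|v_j\|_{\mathcal Y}$. The operator $\mathcal K$ commutes with parabolic dilations, so
$$
(\mathcal Kv)_i=\sum_jK_{i-j}v_j
$$
for operators $K_j$ on $\mathcal Y$. Boundedness on $X_b$ gives $\|K_j\|\le C_b2^{-bj}$ for all $j$ and all $b>1$.

Each $K_j$ is compact. Indeed, $(\partial_t-\Delta)\mathcal Kv=-\nabla\cdot\mathcal Bv$, and $\mathcal Bv$ is bounded away from the space-time origin. This gives a Hölder bound for $\mathcal Kv$ on each dyadic annulus, up to $t=0$.

Consequently $\hat K(z)=\sum K_jz^j$ is a holomorphic family of compact operators on $|z|>2$.

Suppose $\hat K(z)v_0=v_0$, and let $2^b=|z|$. The sequence $v_j=z^{-j}v_0$ defines $v\in X_b$ with $v=\mathcal Kv$. Put
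$$
M=\sup_t|t|^{b/2}\|v(t)\|_\infty<\infty,\qquad \beta_b=\int_0^\infty\tau^{-1/2}(1+\tau)^{-b/2}d\tau .
$$
Using $\rho\ge|t|^{1/2}$ and $\|\nabla e^{\tau\Delta}\|_{\infty\to\infty}\le C\tau^{-1/2}$, we get $M\le C\beta_b(1+\beta_b)M$, with $C$ independent of $b$. Since $\beta_b\to0$, we have $v=0$ for large $|z|$. So $I-\hat K(z)$ is invertible for large $|z|$.

By the analytic Fredholm theorem, $I-\hat K(z)$ is invertible outside a discrete subset of $\{|z|>2\}$. If the circle $|z|=2^b$ misses this set, the inverse is holomorphic near that circle. Its Laurent coefficients $R_j$ satisfy $\sum2^{bj}\|R_j\|<\infty$. Convolution with $(R_j)$ then inverts $I-\mathcal K$ on $X_b$. ∎

### 3.3 The nonlinear problem

We use two standard facts, valid for $0<\tau\le1$. The Neumann heat kernel of $\Omega$ satisfies, for some $\gamma>0$,
$$
(G+|\nabla_xG|+|\nabla_yG|)(x,y,\tau)\le C\,\Gamma(x-y,\tau)\tag{6}
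$$
(see [17]). With $A$ the Stokes operator, $\mathbb P$ the Helmholtz projection, $p>3$ and $1<p_0\le p$, we have (see [18])
$$
\|e^{-\tau A}\mathbb Pg\|_p\le C\tau^{-\frac32(\frac1{p_0}-\frac1p)}\|g\|_{p_0},\qquad
\|e^{-\tau A}\mathbb P\nabla\cdot F\|_p\le C\tau^{-\frac12-\frac3{2p}}\|F\|_{p/2}.\tag{7}
$$

**Parameters.** Since $a<3$, we can fix $1<p_0<3/a$ and $p>3$ with $1/p_0-1/p<2/3$. By Lemma 4, fix $\delta>0$ such that $3\delta\le1-3/p$ and $I-\mathcal K$ is invertible on $X_b$, where $b=a-\delta$. Put $b'=a-1-2\delta>0$.

Translate so that $x_0=0$ and the time interval is $[-T,0)$, with $T<1$. Fix a small $R$ with $\bar B_{2R}\subset\Omega$. Fix $\chi\in C_c^\infty(B_{2R})$ with $0\le\chi\le1$ and $\chi=1$ on $B_R$. Let $\theta\in[\frac12,1]$. Constants below may depend on $R$, but not on $T$ or $\theta$.

**Ansatz.** The unknowns are $(\xi,\psi,u)$ on $\Omega\times(-T,0)$, in the ball
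$$
\|\xi\|_b+\|\psi\|_{b'}+\|\nabla\psi\|_{b'}+\sup_t\|u(t)-e^{-(t+T)A}u_0\|_p\le\varrho .\tag{8}
$$
Extend $\xi$ by zero and define
$$
v=(I-\mathcal K)^{-1}(\chi\xi),\qquad n_1=N+\mathcal Kv=N+v-\chi\xi,\qquad F=f(N)W+\mathcal Bv .
$$
By (5), $(\partial_t-\Delta)n_1=-\nabla\cdot F$ in $\mathbb H$. Let $c_1$ solve the Neumann problem
$$
(\partial_t-\Delta)c_1=\chi n_1+\xi\quad\text{in }\Omega\times(-1,0),\qquad c_1(-1)=0 .
$$
Finally, set
$$
n=\theta n_*+\chi n_1+\xi,\qquad c=c_*+c_1+\psi .
$$

Fix $\varrho>0$ so small that, for $t>-1$, we have $|v|+|\xi|\le N/4$ in $\Omega$ and $|\xi|\le\frac14\min n_*$ outside $B_R$. Then $n\asymp\rho^{-a}$. By (6) and Lemma 3, $|c|+|\nabla c|\lesssim\rho^{1-a}$.

Put $V=W+\mathcal Gv$. In $B_R$ we have $\chi n_1+\xi=N+v$. Hence $\nabla c_1-V$ solves the homogeneous heat equation in $B_R\times(-1,0)$. It is bounded on the parabolic boundary, and therefore throughout. Thus
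$$
|\nabla c-V|\lesssim\rho^{-b'}\quad\text{in }B_R\times(-T,0).\tag{9}
$$

**The equations.** The first two equations of (1) become
$$
(\partial_t-\Delta)\xi=-\nabla\cdot E+e_1,\qquad(\partial_t-\Delta)\psi=e_2,
$$
where
$$
\begin{aligned}
E&=nS(n)\nabla c+nu-\chi F-2n_1\nabla\chi,\\
e_1&=\theta\Delta n_*-\nabla\chi\cdot F-n_1\Delta\chi,\\
e_2&=\Delta c_*+\theta n_*-c-u\cdot\nabla c .
\end{aligned}
$$
We therefore seek a fixed point of the map given by
$$
\begin{aligned}
\tilde\xi&=\int_{-T}^t\!\int_\Omega(\nabla_yG\cdot E+Ge_1)\,dy\,ds,\qquad
\tilde\psi=\int_{-T}^t\!\int_\Omega Ge_2\,dy\,ds,\\
\tilde u&=e^{-(t+T)A}u_0+\int_{-T}^te^{-(t-s)A}\mathbb P\big[n\nabla\phi-\kappa\nabla\cdot(u\otimes u)\big]ds,
\end{aligned}
$$
where $G=G(x,y,t-s)$.

**Contraction.** In $B_R$,
$$
E-nu=\big[f(N+v)V-f(N)W-\mathcal Bv\big]+\big[nS(n)-f(N+v)\big]V+nS(n)(\nabla c-V).
$$

- The first term is a quadratic Taylor remainder. Since $|v|\lesssim\rho^{\delta-a}$ and $|\mathcal Gv|\lesssim\rho^{\delta+1-a}$, it is $O(\rho^{-a-1+2\delta})$.
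- In the second term, $n=N+v+\theta n_*$ and $nS(n)-f(n)=O(n^{q-1})$. So this term is $O(\rho^{a-2}\rho^{1-a})=O(\rho^{-1})$.
- By (9), the third term is $O(\rho^{-2-b'})=O(\rho^{-a-1+2\delta})$.

Outside $B_R$, the function $E-nu$ is bounded. Using $3\delta\le1-3/p$ and the boundedness of $\Omega$, we obtain
$$
|E|+|e_1|\lesssim(1+|u|)\rho^{-b-1+3/p+\delta},\qquad |e_2|\lesssim(1+|u|)\rho^{-b'-1+3/p+\delta}.
$$
Also $\sup_t\|n(t)\|_{p_0}\le C$, since $ap_0<3$.

The same estimates hold for differences, with an extra factor equal to the distance in the norm (8). Indeed, $v,n_1,F,n,c$ and $\nabla c-V$ are bounded affine functions of the unknowns in the weighted norms just used. For the nonlinear terms, use the mean value theorem with $f''(s)=O(s^{q-2})$ and $(sS(s)-f(s))'=O(s^{q-2})$, valid for $s$ bounded away from zero.

By Lemma 3 with $\sigma=\delta$, together with (6) and (7), the left side of (8) for $(\tilde\xi,\tilde\psi,\tilde u)$ tends to zero as $T\to0$. So does the Lipschitz constant of the map. For small $T$ there is therefore a fixed point, and it depends continuously on $\theta$.

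**Conclusion.** The initial data are
$$
n_0=\theta n_*+\chi n_1(-T)>0,\qquad c_0=c_*+c_1(-T)\ge0 .
$$
They are smooth and have vanishing normal derivatives. Smoothness holds because, for $t\le-T$, the pair $(v,\mathcal Gv)$ solves the linearization of (5), which has smooth coefficients.

On each interval $[-T,t_1]$ with $t_1<0$, we have a mild solution of (1) with $n$, $c$, $\nabla c$ bounded and $u\in L^\infty_tL^p_x$, $p>3$. Standard smoothing estimates for the heat and Stokes equations make it classical.

We have $0\le\chi n_1\le2\chi N$, and $\int\chi N\le C_0R^{3-a}$ with $C_0$ independent of $R$. For small $R$, the difference $\int n_0-\int n_*$ is thus negative at $\theta=\frac12$ and positive at $\theta=1$. Choose $\theta$ where it vanishes. Then $\|n_0-n_*\|_{L^1}$ and, by (6), $\|c_0-c_*\|_{W^{1,1}}$ are $O(R^{3-a})$. Their sum is below $\eta$ if $R$ was chosen small enough.

Finally, $|n-N|\lesssim\rho^{\delta-a}$, and $u$ is bounded in $L^p$. This proves Theorem A. ∎

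## 4. Profiles for $\alpha<1/5$: proof of Theorem B

We match a concentrated steady state to a solution near the singular steady state. This strategy is known for scalar problems [12, 14, 19]. Our ODE has order four, and the matching needs two nondegeneracy conditions. We obtain both from a monodromy argument.

Write $w=m-Y$. By (2), system (4) becomes
$$
DU=U^q(m-Y)-\Lambda m,\qquad LY=\Lambda m.\tag{10}
$$
Let a dot denote $r\,d/dr$, and let $X=r^a(m,\,U,\,Y,\,3Y+rY')$. Then
$$
\begin{aligned}
\dot X_1&=X_2-\varepsilon X_1,&\quad \dot X_2&=aX_2-X_2^q(X_1-X_3)+\tfrac{r^2}2\dot X_1,\\
\dot X_3&=X_4-\varepsilon X_3,& \dot X_4&=aX_4+\tfrac{r^2}2(\dot X_3-\dot X_1).
\end{aligned}\tag{11}
$$
This system has the constant solution $X^*=(\xi,\varepsilon\xi,0,0)$, where $(\varepsilon\xi)^q=a\varepsilon$.

The linearization at $X^*$ has the form $\dot v=(A_0+r^2A_1)v$. The matrix $A_0$ is block upper triangular, with diagonal blocks
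$$
\begin{pmatrix}-\varepsilon&1\\-a\varepsilon&a-2\end{pmatrix},\qquad\begin{pmatrix}-\varepsilon&1\\0&a\end{pmatrix}.
$$
Its eigenvalues are $\lambda,\bar\lambda,a,a-3$, where
$$
\lambda=-\mu+i\sigma,\qquad\mu=\tfrac52-a\in(0,\tfrac12],\qquad\sigma=\sqrt{2\varepsilon-\mu^2}>0 .
$$
The inequality $\mu>0$ is exactly the assumption $\alpha<1/5$.

No two eigenvalues differ by an even integer. Hence there is a basis of solutions $\Phi,\bar\Phi,\Phi_0,\Phi_1$, equal respectively to $r^\lambda,r^{\bar\lambda},r^a,r^{a-3}$ times entire functions of $r^2$. The leading coefficient of $\Phi$ is $(\mathbf e,0,0)$, where $\mathbf e$ is an eigenvector of the first block. We take $\Phi_0,\Phi_1$ real, with leading coefficients whose third component is $1$. Put
$$
\mathcal E=\operatorname{span}_{\mathbb C}(\Phi,\bar\Phi,\Phi_0).
$$

### Step 1. Outer solutions

In terms of $g_1=\dot X_1$ and $g_3=\dot X_3$, system (11) reads
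$$
\begin{aligned}
\dot g_1-(2a-3+\tfrac{r^2}2)g_1&=a\varepsilon X_1-(g_1+\varepsilon X_1)^q(X_1-X_3),\\
\dot g_3-(2a-3+\tfrac{r^2}2)g_3&=a\varepsilon X_3-\tfrac{r^2}2g_1 .
\end{aligned}\tag{12}
$$
The operator on the left is inverted by
$$
\mathcal Ih(r)=-\int_r^\infty(r/s)^{2a-3}e^{(r^2-s^2)/4}h(s)\frac{ds}s,\qquad|\mathcal Ih(r)|\le\frac2{r^2}\sup|h| .
$$
Prescribe limits $(X_1^\infty,X_3^\infty)$ near $(\xi,0)$, and write $X_i=X_i^\infty-\int_r^\infty g_i\,ds/s$. Then (12) is a fixed-point equation for $g=(g_1,g_3)$ in the norm $\sup_{r\ge R}r^2|g|$.

At $X^*$, the derivative of the fixed-point map with respect to $g$ is the sum of the uniformly bounded nilpotent operator $g\mapsto(0,-\mathcal I(r^2g_1/2))$ and an operator of norm $O(R^{-2})$. For large $R$, the implicit function theorem gives a $C^1$ family of solutions parametrized by their limits.

The complexified tangent space $\mathcal D$ of this family consists of the linearized solutions with $\dot v_1,\dot v_3=O(r^{-2})$. It has dimension two, and its elements are determined by $v_1(\infty)$ and $v_3(\infty)$.

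For any fixed $r_0>0$, continue the family back to $r_0$. This gives a $C^1$ surface $\Sigma\subset\mathbb R^4$ through $X^*$, tangent to $\mathcal D(r_0)\cap\mathbb R^4$. Solutions starting on $\Sigma$ stay near $X^*$ for all $r\ge r_0$.

### Step 2. Nondegeneracy

**Lemma 5.** We have $\Phi_0\notin\mathcal D$ and $\mathcal D\not\subset\mathcal E$.

*Proof.* Regard the linearized system as a complex ODE in $\zeta=r^2/2$. Let $\mathcal M$ denote analytic continuation once around $\zeta=0$. We claim that
$$
v\in\mathcal D\cap\mathcal E\ \text{ and }\ \mathcal Mv\in\mathcal D\quad\Longrightarrow\quad v=0.\tag{13}
$$
This implies the lemma. First, $\mathcal M\Phi_0$ is a multiple of $\Phi_0$, so $\Phi_0\notin\mathcal D$. Second, $\mathcal M\mathcal E=\mathcal E$. If $\mathcal D\subset\mathcal E$, the planes $\mathcal D$ and $\mathcal M^{-1}\mathcal D$ would meet nontrivially in the three-dimensional space $\mathcal E$, contradicting (13).

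To prove (13), let $V=(v_1,v_3,\zeta\dot v_1,\dot v_3)$. Linearizing (12) gives, for $|\zeta|\ge1$,
$$
\frac{dV_1}{d\zeta}=\frac{V_3}{2\zeta^2},\qquad\frac{dV_2}{d\zeta}=\frac{V_4}{2\zeta},
$$
$$
\frac{dV_3}{d\zeta}=\frac{V_3}2-\varepsilon V_1+\frac{a\varepsilon}2V_2+O\Big(\frac{|V|}{|\zeta|}\Big),\qquad
\frac{dV_4}{d\zeta}=\frac{V_4}2+O\Big(\frac{|V|}{|\zeta|}\Big).
$$
Thus $dV/d\zeta=(B+O(1/|\zeta|))V$, where $B$ is diagonalizable with eigenvalues $0$ and $\frac12$. Use the Euclidean norm in an eigenbasis of $B$.

On the circle $\zeta=se^{i\vartheta}$ we have $\operatorname{Re}(i\zeta)\le0$ for $0\le\vartheta\le\pi$. Hence $d|V|/d\vartheta\le C|V|$ there, with $C$ independent of $s\ge1$. Likewise, $-d|V|/d\vartheta\le C|V|$ for $\pi\le\vartheta\le2\pi$.

By hypothesis, $V$ is bounded on the rays $\vartheta=0$ and $\vartheta=2\pi$. It is therefore bounded for all $s\ge1$ and $0\le\vartheta\le2\pi$.

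It follows that $V_1$ and $V_2-V_4/\zeta$ have derivatives $O(|\zeta|^{-2})$. Their change around the circle tends to zero as $s\to\infty$. So $v$ and $\mathcal Mv$ have the same limits at infinity, and hence $\mathcal Mv=v$.

Thus $v$ is single-valued on $\mathbb C\setminus\{0\}$ and bounded at infinity. Since $v\in\mathcal E$, it is $O(|\zeta|^{-\mu/2})$ at zero, so the singularity is removable. By Liouville's theorem, $v$ is constant. Then $A_0v=0$, and so $v=0$. ∎

### Step 3. Inner solutions

Let $Q$ solve $DQ=Q^q\mathcal AQ$ with $Q(0)=1$. Put $\Theta=Q^\alpha/\alpha$, or $\Theta=\log Q$ if $\alpha=0$. Then $-\Delta\Theta=Q$ in $\mathbb R^3$. This is the Lane–Emden equation with exponent $1/\alpha>5$, or the isothermal equation.

It is classical [20] that the regular radial solution exists globally, has $Q>0$, and is asymptotic to the singular solution. In our notation,
$$
r^a(\mathcal AQ,Q)\to(\xi,\varepsilon\xi)\quad\text{as }r\to\infty .
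$$
This is a nonconstant orbit of a planar autonomous system converging to a hyperbolic focus. Write its deviation from the focus as $\operatorname{Re}(g_Q(r)r^\lambda\mathbf e)$. Then $|\dot g_Q|/|g_Q|$ is bounded by a constant times the deviation, which decays like a power of $r$. Hence $g_Q\to g_\infty\ne0$. In particular, $|\Lambda\mathcal AQ|\lesssim\langle r\rangle^{-5/2}$.

Let $r_0\le1$ and $M\ge1$. Suppose $Y\in C[0,r_0]$ satisfies
$$
|Y|\le M\ell^\mu(\ell+r)^{-1/2}.\tag{14}
$$
Solve the first equation of (10), a Volterra equation, with $U(0)=\ell^{-a}$. Define $g$ by
$$
(X_1,X_2)-(\xi,\varepsilon\xi)=\operatorname{Re}\big(g(r)(r/\ell)^\lambda\mathbf e\big).
$$

**Claim.** For every $\eta\in(0,1)$ there is $R\ge1$ such that, for all small $\ell$ and all $Y$ satisfying (14), the solution $U$ exists and is positive on $[0,r_0]$, and
$$
|g-g_\infty|\le\eta+CMr^2\quad\text{on }[R\ell,r_0],\tag{15}
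$$
$$
|\Lambda m|\le C(1+Mr_0^2)\,\ell^\mu(\ell+r)^{-5/2}\quad\text{on }[0,r_0].\tag{16}
$$
Here $C$ depends only on $\alpha$.

To prove this, rescale by $\hat U(s)=\ell^aU(\ell s)$, and similarly for $m$ and $Y$. Then
$$
D\hat U=\hat U^q(\hat m-\hat Y)-\ell^2\Lambda\hat m,\qquad|\hat Y|\le M\ell^2 .
$$
So $\hat U\to Q$ on compact sets, uniformly in $Y$. This gives (16) on $[0,R\ell]$, and also $g(R\ell)\to g_Q(R)$.

For $r\ge R\ell$ we have $|X_3|\le Mr^2(\ell/r)^\mu$. As long as $(\ell/r)^\mu|g|$ is small, (11) gives
$$
|\dot g|\le C\big((\ell/r)^\mu|g|^2+r^2|g|+Mr^2\big).
$$
Take $R$ large in terms of $M$ and $\eta$. Since $\int_{R\ell}^\infty(\ell/r)^\mu\,dr/r=R^{-\mu}/\mu$, Gronwall's inequality and a continuity argument give (15). The rest of (16) follows from $\Lambda m=\frac12r^{-a}\dot X_1$ and $a+\mu=5/2$. This proves the claim.

For $k\in\mathbb R$, let $\tilde Y$ be the regular radial solution of
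$$
L\tilde Y=\Lambda m\quad\text{on }[0,r_0),\qquad\tilde Y(r_0)=k\ell^\mu .
$$
By (3), $L(\ell^2+r^2)^{-1/2}\ge2(\ell^2+r^2)^{-3/2}$. The maximum principle and (16) give
$$
|\tilde Y|\le C_1(1+Mr_0^2+|k|)\,\ell^\mu(\ell+r)^{-1/2},\tag{17}
$$
where $C_1\ge1$ depends only on $\alpha$.

### Step 4. Matching

Fix $r_0$ so small that $C_1r_0^2\le\frac12$ and the third component of $\Phi_0(r_0)$ is positive. Near $X^*$, write $\Sigma=\{H=0\}$ for a $C^1$ submersion $H=(H_1,H_2)$. Let $dH$ be its differential at $X^*$.

By Lemma 5, we can arrange that $dH(\Phi_0(r_0))=(1,0)$. Then $dH_2(\Phi(r_0))\ne0$. Otherwise $\ker dH_2=\mathcal E(r_0)$, which would give $\mathcal D\subset\mathcal E$.

For real $k$ and $\vartheta$, let
$$
v^{k,\vartheta}=\operatorname{Re}(g_\infty e^{i\vartheta}\Phi)+k'\Phi_0,
$$
where $k'$ is chosen so that $v_3^{k,\vartheta}(r_0)=kr_0^a$. By the preceding paragraph, we can fix $k_0$ and $\vartheta_0$ such that:

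- $\pm dH_1(v^{\pm k_0,\vartheta}(r_0))>0$ for all $\vartheta$;
- $dH_2(v^{k,\vartheta}(r_0))$, which is independent of $k$, is negative at $\vartheta_0$ and positive at $\vartheta_0+\pi$.

Set $M=2C_1(1+k_0)$. For a large integer $j$, consider triples
$$
y\in C[0,r_0],\quad\|y\|_\infty\le M,\qquad|k|\le k_0,\qquad\vartheta\in[\vartheta_0,\vartheta_0+\pi].
$$
Put $\ell=e^{-(\vartheta+2\pi j)/\sigma}$ and $Y=\ell^\mu(\ell+r)^{-1/2}y$. Construct $U$ and $\tilde Y$ as in Step 3, and let
$$
\Xi=r_0^a\big(m,U,\tilde Y,3\tilde Y+r\tilde Y'\big)(r_0)=X^*+O(\ell^\mu).
$$
Map the triple to
$$
\Big(\ell^{-\mu}(\ell+r)^{1/2}\tilde Y,\ \ [k-H_1(\Xi)],\ \ [\vartheta-H_2(\Xi)]\Big),
$$
where the brackets denote nearest-point projection onto the respective intervals. By (17), this is a self-map. It is continuous and compact, so Schauder's theorem gives a fixed point. At the fixed point $Y=\tilde Y$, so (10) holds on $[0,r_0]$.

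Let $j\to\infty$ along any subsequence on which the fixed-point parameters $(k,\vartheta)$ converge. Along a further subsequence, $\ell^{-\mu}(X-X^*)$ converges locally uniformly on $(0,r_0]$ to a linearized solution $v$. By (14) and (15),
$$
v_3=O(r^{2-\mu}),\qquad(v_1,v_2)=\operatorname{Re}(g_\infty e^{i\vartheta}r^\lambda\mathbf e)+O(r^{2-\mu}),\qquad v_3(r_0)=kr_0^a .
$$
The first relation excludes $\Phi_1$, and the other two then give $v=v^{k,\vartheta}$. Thus $\ell^{-\mu}H(\Xi)\to dH(v^{k,\vartheta}(r_0))$.

For large $j$, the sign conditions now exclude fixed points with $k$ or $\vartheta$ at an endpoint. For example, $k=k_0$ would give $H_1(\Xi)>0$ and hence $[k-H_1(\Xi)]<k$.

Therefore $H(\Xi)=0$, that is, $X(r_0)\in\Sigma$. By Step 1, the solution extends to a profile. Since $U(0)=\ell^{-a}\to\infty$, we obtain infinitely many profiles. ∎

## 5. Profiles for $\alpha$ near $1/3$: proof of Theorem C

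In this range there is no positive regular steady state to match. We instead solve a problem in which $Dw/w$ is truncated from above and below. We then show that neither truncation is active.

Define
$$
\mathcal Rg(r)=\int_r^\infty e^{(r^2-s^2)/4}g(s)\,s\,ds .
$$
This operator preserves positivity, inverts $D+\frac12$ on bounded functions, commutes with $D$, and satisfies $\mathcal R1=2$. If $h=3w+rw'$, then $Lw=(D+\frac12)h-\frac\varepsilon2w$. So, for bounded functions, $Lw=P$ is equivalent to
$$
w=\mathcal Ah,\qquad h=\mathcal R(P+\tfrac\varepsilon2w).\tag{18}
$$
The operator $\frac\varepsilon2\mathcal A\mathcal R$ has norm $\varepsilon/3$ on $L^\infty$. Hence (18) defines an order-preserving inverse $L^{-1}$ by a Neumann series.

Let $0<\varepsilon\le1/100$ and $K\ge1$. Put
$$
Z=9+r^2,\qquad w_-=(Z/9)^{-(3-\sqrt\varepsilon)/2},\qquad\omega_-=\frac{Dw_-}{w_-}=\frac{3-\sqrt\varepsilon}Z .
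$$
By (3), $P_-:=Lw_->0$.

### Step 1. The truncated problem

Consider pairs of continuous functions $(\psi,\omega)$ on $[0,\infty)$ with
$$
0\le\psi\le K/\alpha,\qquad\omega_-\le\omega\le K,
$$
in the topology of locally uniform convergence. Define $U$ and $w$ by $DU=\psi U$, $Dw=\omega w$ and $U(0)=w(0)=1$. Let $m=\mathcal AU$ and
$$
F=kU^qw+\tfrac\varepsilon2m,
$$
where $k$ is determined by $\mathcal RF(0)=1$.

Since $q\psi+\omega\le K/\alpha$, we have $\frac14\le k\le\frac12+K/\alpha$. Using also $Dm(r)=\int_0^1(DU)(rs)s^4ds$, we get $0<DF\le(K/\alpha)F$. Set
$$
\tilde U=\mathcal RF,\qquad P=D\tilde U=\mathcal RDF,\qquad\tilde w=L^{-1}P,\qquad\tilde\omega=D\tilde w/\tilde w .
$$
The map
$$
(\psi,\omega)\mapsto\big(P/\tilde U,\ \max\{\omega_-,\min\{K,\tilde\omega\}\}\big)
$$
is a continuous self-map.

Its range is relatively compact. Indeed, $\tilde U$, $P$ and $\tilde w$ have uniform positive lower bounds on compact sets, because $DF\ge k\omega_-U^qw$. Moreover, $P=F-\tilde U/2$ and, by (18), $D\tilde w$ are uniformly Lipschitz on compact sets.

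The Schauder–Tychonoff theorem gives a fixed point. There $\tilde U=U$, and
$$
P=DU,\qquad P+\tfrac12U=kU^qw+\tfrac\varepsilon2m,\qquad L\tilde w=P.\tag{19}
$$
Let $h=3\tilde w+r\tilde w'$, which is positive by (18). Then
$$
r^2\tilde\omega=3-h/\tilde w<3,\qquad r^2\omega\le3.\tag{20}
$$

### Step 2. The upper truncation is inactive

**Claim.** There is $K$, independent of $\varepsilon$, such that every fixed point satisfies $\tilde\omega<K$.

We first record two bounds that are uniform in $K$ and $\varepsilon$. Since $\mathcal RP=U-\frac12\mathcal RU\le1$, equation (18) gives $\tilde w\le\frac12$. Also $\tilde w=m-\mathcal Az$, where
$$
z=U-h=\tfrac12\mathcal R(U-\varepsilon\tilde w),\qquad|z|\le1,\quad|Dz|\le1.\tag{21}
$$

Next, $\tilde w(0)$ is bounded away from zero. Otherwise, along a sequence of fixed points, $\mathcal RP(0)\le3\tilde w(0)\to0$. Then $P\to0$ in $L^1_{\rm loc}([0,\infty),r\,dr)$, and $U\to1$ locally uniformly. By (19), $kw-a/6\to0$ in $L^1(1,3)$. This is impossible, since $\omega\ge\omega_-$ gives $w(r+1)\le\vartheta w(r)$ on $[1,2]$ with a fixed $\vartheta<1$.

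Now suppose the claim fails along a sequence $K\to\infty$. By (20), $\tilde\omega\ge K$ at some $r\le\sqrt{3/K}$. Take $\sqrt K\,r$ as the new radial variable and pass to a subsequence. The exponent $\alpha$ converges to a number larger than $1/5$, and $k/K\to\bar k\ge0$. By (19) and (21), the rescaled functions have locally uniform limits, denoted by the same letters, with
$$
DU=\bar kU^qw,\qquad\tilde w=m-y,\qquad\frac{Dw}w=\min\Big\{1,\frac{D\tilde w}{\tilde w}\Big\},
$$
where $y$ is a constant. The functions $DU$ and $D\tilde w$ also converge locally uniformly. The limit $\tilde w$ is positive, because $\tilde w(0)>0$ and $r^3\tilde w$ is nondecreasing.

At some point $D\tilde w\ge\tilde w$, so $\bar k>0$. Moreover $w=\beta\tilde w$, where $\beta$ is positive, nondecreasing, and constant for $r\ge\sqrt3$.

The equation $(U^\alpha)'=-\alpha\bar krw$ gives $\int_0^\infty rw\,dr<\infty$. Hence $y=U(\infty)/3$.

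Suppose $U(\infty)>0$. Since $w\gtrsim r^{-3}$ for large $r$, we would get $U-U(\infty)\gtrsim1/r$. Then $\tilde w=\mathcal A(U-U(\infty))\gtrsim1/r$, contradicting $\int rw\,dr<\infty$. Therefore $U(\infty)=0$ and $\tilde w=m$.

Let $M=r^3m$, which is nondecreasing. Then
$$
(3m)^\alpha\ge U^\alpha=\alpha\bar k\int_r^\infty\beta Ms^{-2}ds\gtrsim r^2m .
$$
So $U,m\lesssim r^{-a}$. Since $a>5/2$, the integral $I=\int_0^\infty U^{1+\alpha}r^2dr$ is finite, and the boundary terms below vanish. Integrating by parts in two ways gives
$$
I=-\int M(U^\alpha)'\,dr=\alpha\bar k\int\frac{\beta M^2}{r^2}\,dr,
$$
$$
3I=-\int r^3(U^{1+\alpha})'\,dr=(1+\alpha)\bar k\int\frac{\beta MM'}r\,dr\le\frac{1+\alpha}2\,\bar k\int\frac{\beta M^2}{r^2}\,dr .
$$
The last inequality uses $\beta'\ge0$. Thus $3\alpha\le(1+\alpha)/2$, that is, $\alpha\le1/5$. This contradiction proves the claim.

Fix such a $K$. From now on, constants are independent of $\varepsilon$.

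### Step 3. Decay, and the lower truncation for large $r$

Since $F$ is nonincreasing, $U\le2F=2kU^qw+\varepsilon m$. Also $w\le w_-\lesssim\langle r\rangle^{-2.9}$. Young's inequality gives
$$
U\le C\langle r\rangle^{-6}+2\varepsilon m.\tag{22}
$$
Let $M=r^3m$, so that $M'=r^2U$. By (22), $M\lesssim r^{2\varepsilon}$ for $r\ge1$, and hence $U^qw\lesssim r^{-4}$. Now $U\le2F$ gives $M'\le Cr^{-2}+\varepsilon M/r$. Therefore $m,U\lesssim\langle r\rangle^{-a}$.

For lower bounds, suppose $g>0$ and $r^3g$ is nondecreasing. Then $g(s)\ge g(r)e^{-3(s^2-r^2)/(2r^2)}$ for $s\ge r$, so $\mathcal Rg\ge2g/(1+6/r^2)$. Apply this in the inequalities $U\ge\frac\varepsilon2\mathcal Rm$ and $h\ge\frac\varepsilon2\mathcal R\tilde w$. For both $g=m$ and $g=\tilde w$ we obtain
$$
(r^3g)'\ge\frac{\varepsilon r}{r^2+6}\,r^3g .
$$
Both functions are bounded below on $[0,1]$, by Steps 1 and 2. Hence
$$
m,\ \tilde w\gtrsim\langle r\rangle^{-a},\qquad U\gtrsim\varepsilon\langle r\rangle^{-a}.
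$$

Let $\psi^*(r)=\sup_{s\ge r}\psi(s)$. By (20) and $r^2Dm\le3m$, we have $DF/F\le q\psi^*(r)+3/r^2$ on $[r,\infty)$. Since $\psi=\mathcal RDF/\mathcal RF$, it follows that $\psi^*\le q\psi^*+3/r^2$. Thus
$$
\psi\le\frac3{\alpha r^2}.\tag{23}
$$
In particular, $P\lesssim\langle r\rangle^{-a-2}\lesssim L\langle r\rangle^{-a}$ by (3). So $\tilde w\lesssim\langle r\rangle^{-a}$.

Now (18), (22) and $\mathcal RP\le U$ give
$$
3-r^2\tilde\omega=h/\tilde w\le C\big(\langle r\rangle^{-3}+\varepsilon\big).
$$
On the other hand, $3-r^2\omega_-=(27+\sqrt\varepsilon\,r^2)/Z$. Hence there is $R$, independent of $\varepsilon$, such that for all small $\varepsilon$,
$$
\tilde\omega>\omega_-\quad\text{on }[R,\infty).\tag{24}
$$

### Step 4. The lower truncation on $[0,R]$

We first show that $P/P_-$ is strictly decreasing on $[0,R]$ when $\varepsilon$ is small.

Let $\tau=1-\varepsilon m/U$. As $\varepsilon\to0$, we have $\tau\to1$ uniformly on $[0,R]$. By (19), $kU^qw=P+\tau U/2$. Applying $D$ to (19), and using $Dm\ge0$ and $\omega\ge\omega_-$, gives
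$$
\frac{DP}P\ge(q\psi+\omega_-)\Big(1+\frac\tau{2\psi}\Big)-\frac12.\tag{25}
$$
At the limiting parameters $\varepsilon=0$, $q=2/3$, $\tau=1$, the right side equals $3/Z+J$, where
$$
J=\frac23\psi+\frac3{2\psi Z}-\frac16 .
$$
The constraint (23) becomes $\psi\le9/r^2$. Under this constraint, $J\ge4/Z$:

- If $9\le Z\le81$, the arithmetic–geometric mean inequality gives $J\ge2/\sqrt Z-1/6\ge4/Z$.
- If $Z\ge81$, then $9/r^2\le3/(2\sqrt Z)$, so $J$ is decreasing in $\psi$ on the allowed range. Thus $J\ge\dfrac6{r^2}+\dfrac{r^2}{6Z}-\dfrac16\ge\dfrac9{2Z}$.

At $\varepsilon=0$, formula (3) shows that $P_-$ is a multiple of $(Z+10)Z^{-7/2}$. Hence
$$
\frac{DP_-}{P_-}=\frac7Z-\frac2{Z+10}.
$$
So, at the limiting parameters, the right side of (25) exceeds $DP_-/P_-$ by at least $2/(Z+10)$.

The right side of (25) tends to $+\infty$ as $\psi\to0$, uniformly for $r\le R$ and small $\varepsilon$. Also $\psi\le K/\alpha$. By compactness, $DP/P>DP_-/P_-$ on $[0,R]$ for all small $\varepsilon$. Thus $P/P_-$ is strictly decreasing there.

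Put $y=\tilde w/w_-$ and $\varrho=r^4w_-^2e^{-r^2/4}$. The equation $L\tilde w=P$ becomes
$$
(\varrho y')'=\varrho\,\frac{P_-}{w_-}\Big(y-\frac P{P_-}\Big).
$$
We have $\varrho y'=0$ at $r=0$, and $y'(R)<0$ by (24).

Suppose $y'>0$ on a maximal interval $(r_1,r_2)\subset(0,R)$. Then $\varrho y'$ vanishes at both endpoints. We must have $y-P/P_-\ge0$ at $r_1$, since otherwise $\varrho y'$ would become negative just after $r_1$. The function $y-P/P_-$ is strictly increasing on $(r_1,r_2)$, hence positive there. So $\varrho y'$ is strictly increasing on this interval, which is a contradiction.

Therefore $y'\le0$ on $[0,R]$, which means that $\tilde\omega\ge\omega_-$ there.

### Conclusion

Neither truncation is active, so $\omega=\tilde\omega$ and $w=\tilde w/\tilde w(0)$. By (19), the pair
$$
\big(k/\tilde w(0)\big)^{1/q}\,(U,\tilde w)
$$
solves (4). By Step 3, it is a profile. This proves Theorem C and completes the proof of Theorem 1. ∎

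## References

1. J. Zheng, *An optimal result for global existence and boundedness in a three-dimensional Keller–Segel(–Navier)–Stokes system (involving a tensor-valued sensitivity with saturation)*, arXiv:1806.07067.
2. M. Winkler, *Does fluid interaction affect regularity in the three-dimensional Keller–Segel system with saturated sensitivity?*, J. Math. Fluid Mech. 20 (2018); arXiv:1806.09177.
3. Y. Wang, Z. Xiang, *Global existence and boundedness in a Keller–Segel–Stokes system involving a tensor-valued sensitivity with saturation: the 3D case*, J. Differential Equations 261 (2016).
4. D. Horstmann, M. Winkler, *Boundedness vs. blow-up in a chemotaxis system*, J. Differential Equations 215 (2005).
5. M. Winkler, *Finite-time blow-up in the higher-dimensional parabolic–parabolic Keller–Segel system*, J. Math. Pures Appl. 100 (2013).
6. T. Cieślak, C. Stinner, *New critical exponents in a fully parabolic quasilinear Keller–Segel system and applications to volume filling models*, J. Differential Equations 258 (2015).
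7. X. Cao, M. Fuest, *Finite-time blow-up in fully parabolic quasilinear Keller–Segel systems with supercritical exponents*, arXiv:2409.19388.
8. K. Lin, W. Zhang, *Finite-time blow-up criterion for the fully parabolic Keller–Segel system in higher dimension*, arXiv:2612.01090.
9. A. Kiselev, X. Xu, *Suppression of chemotactic explosion by mixing*, Arch. Ration. Mech. Anal. 222 (2016).
10. Z. Hu, A. Kiselev, Y. Yao, *Suppression of chemotactic singularity by buoyancy*, Geom. Funct. Anal. (2025).
11. Z. Li, T. Zhou, *Finite-time blowup for Keller–Segel–Navier–Stokes system in three dimensions*, Comm. Math. Phys. 406 (2025); arXiv:2404.17228.
12. M. A. Herrero, E. Medina, J. J. L. Velázquez, *Self-similar blow-up for a reaction-diffusion system*, J. Comput. Appl. Math. 97 (1998).
13. M. Brenner, P. Constantin, L. Kadanoff, A. Schenkel, S. Venkataramani, *Diffusion, attraction and collapse*, Nonlinearity 12 (1999).
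14. V. T. Nguyen, Z.-A. Wang, K. Zhang, *Infinitely many self-similar blow-up profiles for the Keller–Segel system in dimensions 3 to 9*, arXiv:2503.02263.
15. V. A. Kondrat'ev, *Boundary value problems for elliptic equations in domains with conical or angular points*, Trudy Moskov. Mat. Obshch. 16 (1967).
16. C. Cortázar, M. del Pino, M. Musso, *Green's function and infinite-time bubbling in the critical nonlinear heat equation*, J. Eur. Math. Soc. 22 (2020).
17. S. D. Eidel'man, S. D. Ivasishen, *Investigation of the Green matrix for a homogeneous parabolic boundary value problem*, Trans. Moscow Math. Soc. 23 (1970).
18. Y. Giga, *Solutions for semilinear parabolic equations in $L^p$ and regularity of weak solutions of the Navier–Stokes system*, J. Differential Equations 62 (1986).
19. C. Collot, P. Raphaël, J. Szeftel, *On the stability of type I blow up for the energy super critical heat equation*, Mem. Amer. Math. Soc. 260 (2019).
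20. D. D. Joseph, T. S. Lundgren, *Quasilinear Dirichlet problems driven by positive sources*, Arch. Ration. Mech. Anal. 49 (1973).
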